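\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[The Zener pinning threshold]{The Zener pinning threshold for mean curvature flow through dilute random obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a hypersurface of $\R^d$, $d\geq3$, driven by its mean curvature and a constant force through a Poisson cloud of unit obstacles with small intensity $\rho$. For impenetrable obstacles, the force below which it is pinned and the force above which it advances at a positive speed have the same explicit leading order. This is $\frac\pi2\rho\log(1/\rho)$ when $d=3$, so that the linear law of Zener misses a logarithm, and $\gamma_d\,\rho$ when $d\geq4$. For obstacles of any finite strength the orders are the same. To our knowledge, the order of the thresholds was previously known only in the plane. The proof reduces the random problem to a problem with one obstacle, following a strategy developed for Hamilton-Jacobi equations by Cardaliaguet, Le Bris and Souganidis.
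\end{abstract}

\maketitle

\section{Introduction}

We determine the force needed to drive an interface through a sparse random cloud of obstacles. The interface bounds a growing region of $\R^d$, $d\geq 3$, and has outward normal velocity
\begin{equation}\label{law}
V=H+F-f(x).
\end{equation}
Here $H$ is the sum of the principal curvatures, negative for a ball, and $F>0$ is a constant. The resistance $f\geq0$ is carried by the unit balls centered at the points of a Poisson process of intensity $\rho$. Below a threshold $F_*$ the interface is pinned. Above a threshold $F^*\geq F_*$ it advances at a positive speed and leaves only small holes behind. We find the behavior of both thresholds as $\rho\to0$.

\smallskip
The method comes from a different problem. Cardaliaguet, Le Bris and Souganidis \cite{CLS} perturbed a periodic Hamilton-Jacobi equation by bumps which are present with small probability, and computed the first-order change of the ergodic constant. Their idea is that this term is decided by the behavior at infinity of a corrector for a single bump. The one-bump solution is patched in wherever a bump is isolated, and groups of bumps are rare enough to be handled by a wasteful estimate. Their optimal trajectories are curves, which get around a bump at no cost in dimension two or more, so the coefficient vanishes. A hypersurface cannot get around an obstacle. Moreover, in $\R^3$ the one-obstacle solution is unbounded, and this changes the order of the answer.

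\smallskip
The question is classical in metallurgy, where \eqref{law} models a grain boundary held back by particles. The estimate of Zener, reported in \cite{Sm}, predicts a threshold proportional to the volume fraction of the particles. A logarithmic correction, due to the shape of the dimples in the boundary, was proposed on heuristic grounds by Hellman and Hillert \cite{HH}. The rule that the threshold is the density times the integral of the force of one defect is the strong pinning formula of Labusch \cite{La} and of Larkin and Ovchinnikov \cite{LO}.

\smallskip
Our results are Theorems \ref{thm:pin} and \ref{thm:move}; the definitions are in Section 2. For impenetrable obstacles the two theorems give
\begin{equation}\label{main3}
\lim_{\rho\to0}\frac{F_*}{\rho\log(1/\rho)}=\lim_{\rho\to0}\frac{F^*}{\rho\log(1/\rho)}=\frac\pi2\quad\text{if } d=3,
\end{equation}
and
\begin{equation}\label{main4}
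\lim_{\rho\to0}\frac{F_*}{\rho}=\lim_{\rho\to0}\frac{F^*}{\rho}=\gamma_d\quad\text{if } d\geq4,
\end{equation}
where $\gamma_d\in(0,\infty)$ is the explicit integral \eqref{gamma}. By scaling, the threshold in $\R^3$ for balls of radius $r$ and volume fraction $\phi$ is asymptotic to $\frac{3\phi}{8r}\log\frac1\phi$. For obstacles with a nontrivial Lipschitz profile, however weak, the upper bounds in \eqref{main3} and \eqref{main4} still hold, and the lower bounds hold with a smaller positive constant.

\smallskip
The following formal computation explains the two formulae. Let $n=d-1$ and let $\omega$ be the area of the unit sphere of $\R^n$. Since $F$ is small, an obstacle which holds the interface back pulls a dimple in the shape of a catenoid. A catenoid with neck radius $a$ transmits the force $\omega a^{n-1}$, and it slips off a unit ball if $a>1$. When $n\geq3$ the catenoid has an asymptotic hyperplane. An obstacle at depth $s$ then exerts a force $\omega Q(s)$, found by fitting a catenoid to the ball, and the total force per unit area is $\rho\,\omega\int Q$. When $n=2$ the catenoid grows like $a\log r$. It is cut off only at the distance between dimples, which is about $\rho^{-1/2}$, so its depth is $aD$ with $D=\frac12\log(1/\rho)$. All the obstacles at depth $s\in[0,D]$ take part, each with force $2\pi s/D$, and the total is $\pi\rho D$.

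\smallskip
For the lower bound we need only one stationary barrier, and we may choose the obstacles on which it rests. The upper bound is harder. It must exclude all barriers, including those which are not graphs and those which rest on atypical groups of obstacles. We touch a hypothetical barrier with a test function built from the kernel of the $n$-dimensional Laplacian, regarded as a function on $\R^{n+1}$. This kernel is subharmonic on every hyperplane, so its translates can be added in spite of the nonlinearity of the curvature. An isolated obstacle receives the sharp coefficient given by the one-obstacle problem, and any other obstacle receives a large fixed coefficient. When $d=3$, regions with too many obstacles cannot be excluded, and we absorb their excess by a subharmonic correction.

\smallskip
We now describe the earlier mathematical work. Homogenization of \eqref{law} under positivity assumptions on $F-f$, which rule out pinning, is due to Lions and Souganidis \cite{LS} and Caffarelli and Monneau \cite{CM} in periodic media, and to Armstrong and Cardaliaguet \cite{AC} in random media. Dirr, Dondl and Scheutzow \cite{DDS} proved that Poisson obstacles pin the interface for small positive $F$. We borrow from them the use of Lipschitz percolation. For lattice models, positive speed was studied by Bodineau and Teixeira \cite{BT} and by Dondl and Scheutzow \cite{DS}.

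The closest results concern the plane. Courte, Dondl and Ortiz \cite{CDO} showed that the thresholds are then of order $\sqrt\rho$. Fischer and Ingmanns \cite{FI1} proved quantitative homogenization for fronts with an effective minimal speed, with an application to planar Poisson obstacles when $F\geq C\sqrt\rho$; see \cite{FI2} for their criterion for ballistic behavior. In \cite{FI1} they expect an analogue for $d\geq3$, with a different scaling of the force which is left open. Formulae \eqref{main3} and \eqref{main4} give this scaling and the optimal constant. We do not verify the hypothesis of their homogenization theorem, nor do we claim that $F_*=F^*$ for fixed $\rho$.

\subsection*{Organization of the paper}
Section 2 contains the assumptions, the notion of solution and the facts about catenoids that we need. In Section 3 we estimate the distribution of the obstacles in a flat cylinder. Pinning is proved in Section 4 and ballistic motion in Section 5.

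\subsection*{Notation and terminology}
Throughout, $n=d-1\geq2$. Points of $\R^d$ are written $x=(x',z)$ with $x'\in\R^n$, and $e_d$ is the vertical unit vector. The open ball of radius $r$ centered at $x$ is $B_r(x)$, and $B_r=B_r(0)$. The constants $c,C>0$, and those implied by $\lesssim$, may depend on $d$, on the profile of the obstacles and on the small parameters fixed in a proof, but never on $\rho$. The symbol $o(\cdot)$ refers to the limit $\rho\to0$ and is uniform in all points and obstacles. We always take $\rho$ small enough.

\section{The assumptions and some preliminaries}

\subsection*{The obstacles}
Let $X_i=(y_i,z_i)$ be the points of a Poisson process of intensity $\rho$ in $\R^d$. The obstacles are the balls $\overline B_1(X_i)$, their union is $\mathcal O$, and $f(x)=\max_i\varphi(|x-X_i|)$. The profile $\varphi$ is of one of two types:
\begin{itemize}
\item[(H)] $\varphi=+\infty$ on $[0,1]$ and $\varphi=0$ on $(1,\infty)$;
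\item[(S)] $\varphi\geq0$ is Lipschitz, is not identically zero and vanishes on $[1,\infty)$.
\end{itemize}

\subsection*{The evolution}
We follow the closed set $Z_t$ which has not been invaded at time $t$. For a symmetric matrix $X$ and a unit vector $\nu$, let $\tr_\nu X=\tr X-\langle X\nu,\nu\rangle$. For $\Psi\in C^2$ set $\M\Psi=\tr_\nu\nabla^2\Psi$ with $\nu=\nabla\Psi/|\nabla\Psi|$. Where $\nabla\Psi=0$, take the minimum over $\nu$. Then $\M\Psi$ is lower semicontinuous.

A closed set $Z\subset\R^d\times[0,\infty)$ is a \emph{set flow} if
\begin{equation}\label{flow}
\partial_t\Psi\geq\M\Psi+(F-f)|\nabla\Psi|
\end{equation}
at every point with $t>0$ and $f<\infty$ at which the restriction to $Z$ of a $C^2$ function $\Psi$ has a local maximum. We use the following standard facts; see \cite{BSS,I}.
\begin{itemize}
\item The inequality \eqref{flow} also holds at local maxima with respect to the past.
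\item The closure of a union of set flows is a set flow. Among the set flows whose initial slice lies in a given closed set containing $\{f=\infty\}$, there is a largest one.
\item For (S), the largest set flow is $\{u\leq0\}$, where $u$ is the viscosity solution of the level-set equation for \eqref{law}.
\end{itemize}

The \emph{motion} is the largest set flow starting from $\{z\geq0\}\cup\{f=\infty\}$. It is \emph{pinned} if there is a continuous function $\psi$ such that $\{z\geq\psi(x')\}\subset Z_t$ for all $t$. It is \emph{ballistic} if there are $c_0,C_0>0$ such that, for all large $t$, every connected component of $Z_t$ which meets $B_{c_0t}$ has diameter at most $C_0\log t$. The two properties are incompatible, and $Z$ decreases with $F$. We set
\[
F_*=\sup\{F:\text{a.s. pinned}\}\leq F^*=\inf\{F:\text{a.s. ballistic}\}.
\]

A closed set $U$ is a \emph{barrier} in an open set $\Omega$ if
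\begin{equation}\label{barrier}
\M\Psi+(F-f)|\nabla\Psi|\leq0
\end{equation}
at every point of $\Omega\cap\{f<\infty\}$ at which $\Psi|_U$ has a local maximum; compare \cite{W}. This is a local property and it is preserved by finite unions. If $U$ is a barrier in $\R^d$, then $U\times[0,\infty)$ is a set flow. A region with $C^2$ boundary is a barrier if $H+F\leq f$ on the boundary. For the region above the graph of $w$, $H=\operatorname{div}(\nabla w/\sqrt{1+|\nabla w|^2})$.

\subsection*{Catenoids and the constant}
Let $\Theta(t)=\int_1^t(u^{2n-2}-1)^{-1/2}du$. The vertical catenoid with neck radius $a$ and neck at height $h$ is
\[
|z-h|=a\,\Theta(r/a),\qquad r=|x'|\geq a.
\]
Its upper sheet has slope $a^{n-1}r^{1-n}(1+o(1))$ as $r/a\to\infty$.

Assume first that $n\geq3$. Then $\Theta_\infty=\Theta(\infty)$ is finite, and the upper sheet is asymptotic to the height $s=h+a\Theta_\infty$. The catenoid meets $\overline B_1$ if and only if $(s,a)$ belongs to
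\[
\mathcal K=\{0\leq a\leq1,\ |s-a\Theta_\infty|\leq m(a)\},\qquad m(a)=\max_{a\leq r\leq1}\big(a\Theta(r/a)+\sqrt{1-r^2}\big),
\]
where $m(0)=1$. It meets $B_1$ if $(s,a)$ is an interior point of $\mathcal K$. Since $\Theta$ is concave, $a\Theta(r/a)$ is jointly concave in $(a,r)$. Hence $m$ is concave and $\mathcal K$ is compact and convex. Let $J$ be its projection on the $s$-axis. The function $a(s)=\max\{a:(s,a)\in\mathcal K\}$ is concave and continuous on $J$. We define
\begin{equation}\label{gamma}
Q(s)=a(s)^{n-1}\mathbf 1_J(s),\qquad\gamma_d=\omega\int Q(s)\,ds.
\end{equation}

When $n=2$ we set $J=[0,1]$ and $Q(s)=s\mathbf 1_J(s)$. In all dimensions, let
\[
L=\log\frac1\rho,\qquad D=\begin{cases}L/2&\text{if }n=2,\\1&\text{if }n\geq3,\end{cases}\qquad F_\rho=\omega\rho D\int Q.
\]
Thus $F_\rho=\frac\pi2\rho L$ if $d=3$ and $F_\rho=\gamma_d\rho$ if $d\geq4$.

\subsection*{The scales and the kernels}
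We use the lengths
\[
W=DL^{1/10},\quad r_1=L^{10},\quad \ell=\rho^{-1/(4d)},\quad r_2=\ell^{1/2},\quad \lambda=\rho^{-1/2}L^{-1/4},\quad\Lambda=\rho^{-1/2}L^{1/5}.
\]
They satisfy $D\ll W\ll r_1\ll r_2\ll\ell\ll\lambda\ll\Lambda$ and
\begin{equation}\label{scales}
W/\Lambda^2=o(\rho D),\qquad W\lambda/\Lambda=o(D),\qquad\rho W\lambda^2=DL^{-2/5}.
\end{equation}
The number $N=\rho D\lambda^n$ equals $L^{1/2}/2$ if $n=2$ and exceeds $\rho^{-1/3}$ if $n\geq3$.

Fix a smooth nonincreasing $\chi$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Set
\[
G_\pm(r)=\int_{\max(r,1)}^\infty t^{1-n}\Big(1\pm\frac1{2\sqrt t}\Big)\chi(t/\lambda)\,dt,\qquad\kappa(r)=-r^{1-n}\lambda^{-1}\chi'(r/\lambda).
\]
Then $0\leq G_-\leq G_+$, $0\leq\kappa\lesssim\lambda^{-n}$, $|\kappa'|\lesssim\lambda^{-n-1}$ and $\int_{\R^n}\kappa(|x'|)dx'=\omega$. For $1\leq r\leq\lambda$ we have $G_\pm(r)=\log(\lambda/r)+O(1)$ if $n=2$, and $G_\pm(r)\lesssim r^{2-n}$ if $n\geq3$.

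For $r=|x'|>1$, a direct computation in $\R^n$ gives
\begin{equation}\label{Gplus}
\Delta\big(-G_+(|x'|)\big)\leq-\kappa(r)-\tfrac14r^{-n-1/2}\mathbf 1_{\{r\leq\lambda/2\}}.
\end{equation}
We use $G_-$ as a radial function in $\R^{n+1}$. For $r=|x|>1$ and every unit vector $\nu$,
\begin{equation}\label{Gminus}
\tr_\nu\nabla^2\big(-G_-(|x|)\big)\geq-\kappa(r)+\tfrac14r^{-n-1/2}\mathbf 1_{\{r\leq\lambda/2\}}.
\end{equation}
Indeed, with $\Phi=-r^{n-1}G_-'$ and $\beta=\langle x,\nu\rangle^2/r^2$, the left-hand side equals $\beta nr^{-n}\Phi+(1-\beta)r^{1-n}\Phi'$. Without the cutoff and the lower order term, \eqref{Gminus} is the classical subharmonicity of the Riesz kernel on $n$-planes; see \cite{HL}.

\section{The obstacles in a flat cylinder}

Let $\mathcal C=\{|x'|\leq\Lambda,\ |z|\leq3W\}$. We call \emph{pins} the Poisson points in $\mathcal C$. Given $\eta\in(0,1)$, a member $X_i$ of a family of points is \emph{regular} in that family if
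\begin{equation}\label{regular}
|y_i-y_j|\geq\ell\ \text{ for all }j\neq i\qquad\text{and}\qquad\sum_{j\neq i}G_+(|y_i-y_j|)\leq\eta D.
\end{equation}
Let $q\geq0$ be Lipschitz with compact support. For $|x'|\leq3\Lambda/4$ and $|\zeta|\leq2W$ we set
\[
S(x',\zeta)=\sum_{\text{pins}}q\Big(\frac{\zeta-z_i}D\Big)\kappa(|x'-y_i|),\qquad I(x')=\lambda^{-n}\,\#\{\text{irregular pins}:|x'-y_i|\leq\lambda\}.
\]
The mean of $S$ is $\overline S=\omega\rho D\int q$.

\begin{prop}\label{prop:count}
For each $A\geq1$ there is $k=k(d,A)$ such that, for all $q$, $\eta$, $M\geq1$ and small $\rho$, the following hold with probability at least $1-\rho^A$.
\begin{itemize}
\item[(i)] Every ball of $\R^n$ of radius $2\ell$ contains at most $k$ of the $y_i$. Every ball of radius $r\leq4\lambda$ contains at most $C(L+\rho Wr^n)$.
\item[(ii)] $\sum_iG_+((|y_i|-1)_+)\leq CD$.
\item[(iii)] There is a smooth function $g$ on $\{|x'|\leq\Lambda\}$ such that $0\leq g\leq o(W)$, $\lambda|\nabla g|\leq o(D)$, $|\nabla^2g|\leq\rho L^2$ and
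\[
S(x',\zeta)+MI(x')\leq\overline S+2\eta\rho D+\Delta g(x')\quad\text{for all }x',\zeta.
\]
\end{itemize}
Moreover, with probability tending to one,
\begin{itemize}
\item[(iv)] $S(x',\zeta)-MI(x')\geq\overline S-2\eta\rho D$ for all $x',\zeta$.
\end{itemize}
\end{prop}

We record some consequences of (i). First,
\begin{equation}\label{density}
\lambda^{-n}\,\#\{i:|x'-y_i|\leq\lambda\}\lesssim\rho L^{3/2}.
\end{equation}
Next, let $r\geq1$ and sum over the pins with $r\leq|x'-y_i|\leq\lambda$. A decomposition into dyadic annuli gives
\begin{equation}\label{sums}
\sum|x'-y_i|^{1-n}\lesssim L(r^{1-n}+\rho^{1/2}),\qquad\sum|x'-y_i|^{-n}\lesssim L(r^{-n}+\rho L^2),
\end{equation}
and, if $n\geq3$,
\begin{equation}\label{sums3}
\sum|x'-y_i|^{2-n}\lesssim Lr^{2-n}+L^{-2/5}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:count}]
A Poisson variable with mean $\mu$ is at least $t$ with probability at most $(e\mu/t)^t$. It is enough to check (i) for dyadic radii and centers on a grid, and this is a union bound over at most $\rho^{-n}$ balls. For balls of radius comparable to $\ell$ we have $\mu\leq\rho^{1/2}$, which gives $k$. For the second bound we take $t=C(L+\mu)$.

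Partition $\R^n$ into cubes of side $\lambda$, called cells. At most $CL^{n/2}$ of them meet $\{|x'|\leq\Lambda\}$. All the quantities attached to a cell below depend only on the pins within horizontal distance $C\lambda$ of it. A sum over cells therefore splits into a bounded number of sums of independent terms.

We claim that, for each cell and all $t\geq0$,
\begin{equation}\label{bern}
\mathbb P\Big(\lambda^n\sup|S-\overline S|\geq\eta N+t\Big)\leq Le^{-c(N+t)},
\end{equation}
where the supremum is over $x'$ in the cell and $|\zeta|\leq2W$. Divide the range of $(x'/\lambda,\zeta/D)$ into $O(L^{1/10})$ boxes of small fixed side. On each box, bound every summand of $S$ by its supremum and its infimum over the box. If the side is small enough, the resulting sums have means within $\eta\rho D/2$ of $\overline S$. Their terms are $O(\lambda^{-n})$, and the expected number of nonzero terms is $O(N)$. Bernstein's inequality gives \eqref{bern}.

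\smallskip
\emph{The case $n\geq3$.} Property (ii) follows from (i) and \eqref{sums3}. By \eqref{sums3}, the first condition in \eqref{regular} implies the second. Partition $\R^n$ into cubes of side $\ell$, and mark a cube if its $\ell$-neighborhood contains two of the $y_i$. The marks have finite range of dependence and probability $O((\rho W\ell^n)^2)$. The expected number of marked cubes near a cell is thus at most $N\rho^{1/2}$. Outside an event of probability $\rho^{A+1}$, this number is at most $C(N\rho^{1/2}+L)$ for all cells. Together with (i) this gives $I=o(\rho D)$. Since $N\geq\rho^{-1/3}$, \eqref{bern} yields (iv), and also (iii) with $g=0$.

\smallskip
\emph{The case $n=2$.} A ball of radius $8\lambda$ contains on average $O(L^{3/5})$ of the $y_i$. The Poisson bound shows that, outside an event of probability $\rho^{A+1}$,
\begin{equation}\label{column}
\text{every ball of radius $4\lambda$ contains at most $CL/\log L$ of the $y_i$.}
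\end{equation}
Since $e^{G_+(r)}\lesssim\lambda/\max(r,1)$ for $r\leq\lambda$, the exponential formula for Poisson sums gives, for any fixed $y$,
\[
\mathbb E\exp\Big(\sum_iG_+((|y-y_i|-1)_+)\Big)\leq e^{C\rho W\lambda^2}=e^{o(D)}.
\]
This proves (ii). By the Mecke formula, it also shows that a given cell contains an irregular pin with probability at most $\rho^c$. So there is no irregular pin with probability tending to one, and (iv) follows from \eqref{bern}. Moreover, outside an event of probability $\rho^{A+1}$, at most $C$ cells contain an irregular pin. By \eqref{column}, there are then at most $CL/\log L$ irregular pins.

For the cell with center $y$, define the excess
\[
e_y=\lambda^2\sup\,(S+MI-\overline S-\eta\rho D)_+,
\]
with the supremum as in \eqref{bern}. By \eqref{column}, $e_y\lesssim L/\log L$. Let $e_y^0$ be the same quantity without $MI$. By \eqref{bern}, $\mathbb Ee^{ce_y^0}\leq1+e^{-c\sqrt L}$ for some $c>0$. Hence $\sum_ye_y^0\leq CL$ outside an event of probability $\rho^{A+1}$. The irregular pins add $O(L/\log L)$, so $\sum_ye_y\lesssim L$. Set
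\[
g(x')=\sum_ye_y\log\big(1+|x'-y|^2/\lambda^2\big).
\]
Each logarithm is subharmonic, and its Laplacian is at least $\lambda^{-2}$ on its own cell. This gives the inequality in (iii). We also have $0\leq g\lesssim L\log L=o(W)$ and $|\nabla^2g|\lesssim L\lambda^{-2}=\rho L^{3/2}$. Finally, splitting the sum at distance $\lambda\sqrt{\log L}$, we find
\[
\lambda|\nabla g(x')|\lesssim\sum_y\frac{e_y}{1+|x'-y|/\lambda}\lesssim\frac L{\sqrt{\log L}}=o(D).\qedhere
\]
\end{proof}

\section{Pinning below the threshold}

\begin{thm}\label{thm:pin}
Assume {\rm(H)} and let $\delta>0$. If $\rho$ is small enough and $F\leq(1-\delta)F_\rho$, the motion is almost surely pinned. For each profile of type {\rm(S)} there is $c>0$ such that the same is true for $F\leq cF_\rho$.
\end{thm}

The barrier will be a graph away from the obstacles on which it rests. We first construct the piece that is used near one of them. In the lemma, $r=|x'|$ and the only obstacle is centered at the origin.

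\begin{lem}\label{lem:one}
Let $\delta>0$. There are a compact interval $J'$, a continuous function $q:J'\to(0,1]$ and $\eta_0>0$ such that $\int_{J'}q>0$, $\int_{J'}q\geq(1-\delta)\int Q$ in case {\rm(H)}, and the following holds for small $\rho$ and $F\leq F_\rho$.

Let $s\in J'$, $|s'-s|\leq\eta_0$ and $w_0(r)=s'D-q(s)G_+(r)$. There is a closed set $U_0\subset\{r\leq r_2,\ z\geq-2\}$ which is a barrier in $\{r<r_2\}$. In $\{r_1/2\leq r\leq r_2\}$ it is the region above the graph of a radial function $v$, it contains $\{r\leq r_1,\ z\geq v(r_1)\}$, and
\begin{equation}\label{cross}
v(r_1)\leq w_0(r_1)-cr_1^{2-n},\qquad v(r_2)\geq w_0(r_2)+cr_1^{2-n}.
\end{equation}
\end{lem}

\begin{proof}
A hypersurface of revolution whose profile makes the angle $\theta$ with the horizontal has $H=-F$ if
\begin{equation}\label{delaunay}
r^{n-1}\sin\theta=p-Fr^n/n
\end{equation}
for a constant $p$. For $p$ in a compact subset of $(0,1]$ and $r\leq r_2$, it has a neck and two symmetric sheets. As $F\to0$ it converges locally uniformly to the catenoid with $a^{n-1}=p$. Since $Fr_2^n\to0$, its upper sheet $v$ satisfies
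\begin{equation}\label{slope}
v'(r)=p\,r^{1-n}(1+o(1))\quad\text{on }[r_1,r_2].
\end{equation}
If $n\geq3$, the height of $v(2r_1)$ above the neck tends to $a\Theta_\infty$.

\smallskip
Assume (H). Suppose that a vertical translate of this hypersurface meets $B_1$, at a height $z_c$. Let $U_0$ be the set $\{r\leq r_2,\ z\geq z_c\}$ minus the open region between the two sheets. Its bottom is a disc inside $B_1$, where \eqref{barrier} is void. So $U_0$ is a barrier, and it remains to choose $p$ and the translation.

If $n\geq3$, take $J'$ in the interior of $J$ and $\ep>0$ so small that $(s,a(s)-\ep)$ is interior to $\mathcal K$ for all $s\in J'$. Let $p=(a(s)-\ep)^{n-1}$ and $q(s)=(1-\ep)p$. Translate the hypersurface so that $v(2r_1)=w_0(2r_1)=s'+o(1)$. It meets $B_1$ if $\eta_0$ is small. Since $w_0'=q(s)r^{1-n}(1+o(1))$ on $[r_1,r_2]$, \eqref{cross} follows from \eqref{slope}.

If $n=2$, take $p=1-\ep$ and put the neck at height $0$. Let $J'=[\ep,p-\ep]$, $\eta_0=\ep/50$ and $q(s)=s-2\eta_0$. On $[r_1,r_2]$,
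\[
w_0(r)-v(r)=(s'-q(s))D-(p-q(s))\log r+o(D).
\]
Here $\eta_0\leq s'-q(s)\leq3\eta_0$, $p-q(s)\geq\ep$, $\log r_1=o(D)$ and $\log r_2=D/12$. This gives \eqref{cross}. In both cases $\int_{J'}q$ can be made as close to $\int Q$ as we wish.

\smallskip
Assume (S). There are $b,b'>0$ and a point $(0,z_0)$ such that $f\geq b'$ on $B_{3b}((0,z_0))\subset B_1$. Let $\phi_0$ be smooth and nondecreasing, zero near $0$ and equal to $1$ on $[b,\infty)$. Replace $p$ by $p\phi_0(r)$ in \eqref{delaunay}. For a small fixed $p$, this defines a smooth radial graph $v$ with $|v'|\leq1$ and
\[
H+F=p\,r^{1-n}\phi_0'(r)\leq b'\mathbf 1_{\{r\leq b\}}.
\]
The region above it is a barrier whenever $|v(0)-z_0|\leq b$, and \eqref{slope} holds. If $n=2$, we take $v(0)=z_0$ and argue as above with this $p$ and $\ep=p/4$. If $n\geq3$, then $v(2r_1)-v(0)$ tends to a constant $h_p$. We take $J'=z_0+h_p+[-b/4,b/4]$, $\eta_0=b/4$ and $q=p/2$, and we again impose $v(2r_1)=w_0(2r_1)$.
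\end{proof}

We use two results from percolation.
\begin{itemize}
\item A field of open sites or bonds with a fixed range of dependence, in which each is open with probability close enough to one, dominates an independent field with any prescribed parameter less than one \cite{LSS}.
\item In independent site percolation on $\Z^{n+1}$ with parameter close to one, there is almost surely a function $h:\Z^n\to\{1,2,\dots\}$ whose graph is open and whose values at neighboring sites differ by at most one \cite{DDGHS}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:pin}]
Let $J'$, $q$ and $\eta_0$ be given by Lemma \ref{lem:one}. For a small $\ep>0$, choose a Lipschitz $q^-\geq0$ such that $\int q^-\geq(1-\delta)\int_{J'}q$ and
\[
q^-(s)\leq q(s')\mathbf 1_{J'}(s')\quad\text{whenever }|s-s'|\leq\ep.
\]
We apply Proposition \ref{prop:count} with $q^-$, $M=\max(1,\sup\lambda^n\kappa)$ and $\eta\leq\eta_0$. We show that the motion is pinned if $F\leq\overline S-3\eta\rho D$. Since $\delta$ and $\eta$ are arbitrarily small, this proves the theorem.

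\smallskip
\emph{The mean surface.} Declare $(m,j)\in\Z^n\times\Z$ open if (i) and (iv) hold in the translate of $\mathcal C$ centered at $(m\Lambda/n,\,L^3+jW/n)$. The range of dependence is bounded and the probability tends to one. So almost surely there is an open graph $h$ as above. Consider the function equal to $L^3+h(m)W/n$ on the cube of side $\Lambda/n$ centered at $m\Lambda/n$, and mollify it at scale $\Lambda/(10n)$. The result $\psi\geq L^3$ satisfies
\[
|\nabla\psi|\lesssim W/\Lambda,\qquad|\nabla^2\psi|\lesssim W/\Lambda^2=o(\rho D).
\]
On each cube it differs by at most $W$ from the height of the center of the corresponding open cylinder.

Call a Poisson point a candidate if $s_i=(\psi(y_i)-z_i)/D\in J'$, and select it if it is regular in the family of all candidates. The candidates within horizontal distance $10\lambda$ of a cube are pins of its cylinder. Hence \eqref{sums} and \eqref{sums3} hold for the selected points. Moreover, a candidate within distance $\lambda$ of the cube is selected if it is regular among the pins of the cylinder. By \eqref{scales}, $\psi$ varies by $o(D)$ over a distance $\lambda$. Thus (iv) gives, with $q_i=q(s_i)$,
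\begin{equation}\label{enough}
\sum_{\rm selected}q_i\,\kappa(|x'-y_i|)\geq\overline S-2\eta\rho D\quad\text{for all }x'.
\end{equation}

\smallskip
\emph{Away from the obstacles.} Let
\[
w(x')=\psi(x')-\sum_{\rm selected}q_iG_+(|x'-y_i|).
\]
By (i), $\psi-CL^2\leq w\leq\psi$. Consider a point whose distance $r$ to the nearest selected $y_i$ is at least $r_1$. By \eqref{sums},
\[
|H-\Delta w|\lesssim|\nabla w|^2|\nabla^2w|\lesssim L^3(r^{2-2n}+\rho)(r^{-n}+\rho L^2)\leq o(r^{-n-1/2})\mathbf 1_{\{r\leq\lambda/2\}}+o(\rho).
\]
The $q_i$ are bounded below, so the first term on the right is absorbed by the last term of \eqref{Gplus}. With \eqref{enough} we obtain $H\leq-\overline S+2\eta\rho D+o(\rho D)\leq-F$.

\smallskip
\emph{Near the obstacles.} Let $X_i$ be selected. By \eqref{regular} and \eqref{sums}, $\psi$ and the other terms of $w$ have total gradient $O(L/\ell)$ on $\{|x'-y_i|\leq r_2\}$. So, in this ball,
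\[
w(x')=z_i+s'D-q_iG_+(|x'-y_i|)+o(r_1^{2-n})\quad\text{with }|s'-s_i|\leq\eta.
\]
Let $U_i$ be the translate by $X_i$ of the set given by Lemma \ref{lem:one}. We define $U$ to be
\begin{itemize}
\item $U_i$ where $|x'-y_i|\leq r_1$ for a selected $X_i$,
\item $U_i\cup\{z\geq w\}$ where $r_1\leq|x'-y_i|\leq r_2$,
\item $\{z\geq w\}$ elsewhere.
\end{itemize}
By \eqref{cross}, the union equals $U_i$ near $|x'-y_i|=r_1$ and equals $\{z\geq w\}$ near $|x'-y_i|=r_2$. Hence $U$ is locally a finite union of barriers. It lies in $\{z\geq0\}$ and contains $\{z\geq\psi+1\}$. Since the motion is the largest set flow, $U\subset Z_t$ for all $t$.
\end{proof}

\section{Ballistic motion above the threshold}

\begin{thm}\label{thm:move}
For each $\delta>0$ there is $\rho_0=\rho_0(d,\delta)>0$ such that, if $\rho<\rho_0$ and $F\geq(1+\delta)F_\rho$, the motion is almost surely ballistic. This holds for {\rm(H)} and for every profile of type {\rm(S)}, with deterministic constants $c_0$ and $C_0$ which do not depend on the profile.
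\end{thm}

A set flow for (S) is also a set flow for (H). By monotonicity, we may therefore assume throughout this section that (H) holds and that $F=(1+\delta)F_\rho$. The proof has three parts: we exclude barriers in a large ball, deduce that the ball is invaded in a bounded time, and conclude by percolation.

\subsection*{There are no barriers}
Let $R=\rho^{-2}$, and call a connected set \emph{large} if its diameter is at least $R$. A \emph{blocking set} is a compact set $U\subset\overline B_{10R}$ which is a barrier in $B_{10R}$, has only large components, misses $B_R$ and meets $\overline B_{5R}$.

\begin{prop}\label{prop:none}
There is an event, determined by the Poisson points in $\overline B_{11R}$ and with probability tending to one as $\rho\to0$, on which no blocking set exists.
\end{prop}

The one-obstacle problem enters through the next lemma. Fix a vertical axis, let $r$ be the distance to it, and let $|\zeta|\leq3W/2$. For $0<a\leq2$, consider the catenoid around this axis with neck radius $a$ whose upper sheet contains the circle $\{r=2r_1,\ z=\zeta\}$. Let $\Gamma_a$ be its part in $\{r\leq2r_1\}$, and let $C_a$ be the compact region between the two sheets of $\Gamma_a$. The height of $C_a$ is $O(\log L)$ if $n=2$ and $O(1)$ if $n\geq3$.

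\begin{lem}\label{lem:cat}
Assume that the cylinder $\{r<3r_1,\ |z|<2W\}$ meets at most one obstacle, and that this obstacle is centered within distance $1/2$ of the axis. Let $U$ be a barrier in the cylinder which has no point there with $z<-1$, or with $r=2r_1$ and $z\leq\zeta$. If $\Gamma_a$ misses the obstacle for all $a\in[a_0,2]$, then $U\cap C_{a_0}=\emptyset$.
\end{lem}

\begin{proof}
Start with a translate of $C_2$ lying below $z=-1$, raise it to $C_2$, and then decrease $a$ to $a_0$. All these catenoids miss the obstacle. A first contact with $U$ cannot occur on $\{r=2r_1\}$, so it would occur at an interior point of a catenoid. There the signed distance $\Psi$ to the catenoid has a local maximum on $U$, with $\M\Psi=0$ and $|\nabla\Psi|=1$. This contradicts \eqref{barrier}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:none}]
\emph{Step 1: reduction to a cylinder.} Suppose that $U$ is a blocking set, and let $x_*$ be one of its points closest to the origin. Take coordinates centered at $x_*$ with $e_d$ pointing radially outward. Since $\Lambda^2/R\to0$, the part of $U$ in $B_{3\Lambda}$ lies in $\{z\geq-1/2\}$.

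For some $A=A(d)$, there is a deterministic family of at most $\rho^{1-A}$ orthonormal frames which approximates every such frame to within $1/2$ on $B_{3\Lambda}$. In one of them,
\begin{equation}\label{flat}
U\cap\mathcal C\subset\{z\geq-1\}\qquad\text{and}\qquad|x_*|\leq1.
\end{equation}

Let $k$ be given by Proposition \ref{prop:count} for this $A$, and set
\[
b=2^{n+2}k,\qquad t_j=8(2b)^j,\qquad\bar q=2^{n+2}t_k.
\]
For a small $\ep>0$ we can choose Lipschitz functions $q$ and $q^+$ with compact support such that $0\leq q\leq3/2$, $\int q^+\leq(1+\delta/4)\int Q$ and, whenever $|s-s'|\leq\ep$,
\begin{equation}\label{major}
q^+(s)\geq q(s'),\qquad\text{and}\qquad q(s)\geq Q(s')+\ep\ \text{ if }s'\in J.
\end{equation}
Take $\eta\leq\ep/(4\bar q)$ with $2\eta\rho D\leq\delta F_\rho/4$, and $M=\max(1,\bar q\sup\lambda^n\kappa)$. Our event is that (i), (ii) and (iii) of Proposition \ref{prop:count} hold, with $q^+$, in all the frames of the family. Its probability is at least $1-\rho$. We show that on this event \eqref{flat} is impossible.

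\smallskip
\emph{Step 2: the test function.} Let $\psi(x')=g(x')-4W|x'|^2/\Lambda^2$. By \eqref{scales} and (iii),
\begin{equation}\label{psi}
\lambda|\nabla\psi|=o(D),\qquad|\nabla^2\psi|\lesssim\rho L^2,\qquad\Delta\psi=\Delta g-o(\rho D).
\end{equation}
For $|\sigma|\leq W$ define
\[
\Psi_\sigma(x)=\sigma+\psi(x')-z-\sum_{\rm pins}q_i\,G_-(|x-X_i|),
\]
where $q_i=\bar q$ if $X_i$ is irregular and, if $X_i$ is regular,
\[
q_i=q(s_i)+L^{-2},\qquad s_i=\frac{\sigma+\psi(y_i)-z_i}D.
\]
This function is continuous in $(x,\sigma)$ and smooth outside $\mathcal O$. By \eqref{sums}, at any point of $\mathcal C$, the function $\psi$ and the pins at horizontal distance at least $\ell/2$ contribute $O(L/\ell)$ to its gradient.

Let $X_i$ be regular and $r=|x'-y_i|$. Since $W\ll r_1$, on $\mathcal C\cap\{r_1\leq r\leq3r_1\}$ we have
\begin{equation}\label{near}
\Psi_\sigma(x)=c_i-z-q_iG_-(r)+o(q_ir_1^{2-n}),
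\end{equation}
where the constant $c_i$ satisfies, by \eqref{regular},
\begin{equation}\label{ci}
|c_i-\sigma-\psi(y_i)|\leq\bar q\eta D\leq\ep D/4.
\end{equation}

Let $K$ be the compact set obtained from $U\cap\mathcal C$ by removing the open tubes $\{|x'-y_i|<r_1\}$ around the regular pins. We claim that
\begin{equation}\label{claim}
\Psi_\sigma<0\ \text{ on }K\quad\text{for all }|\sigma|\leq W.
\end{equation}
This holds for $\sigma=-W$, by \eqref{flat} and $g\leq o(W)$. If it fails, there is a first $\sigma$ for which $\Psi=\Psi_\sigma$ has maximum $0$ on $K$, attained at some point $x$. Then
\[
-1\leq z\leq\sigma+\psi(x')\leq W+o(W).
\]
In particular $|x'|\leq3\Lambda/5$, so $x$ is far from the boundary of $\mathcal C$. Regular obstacles lie inside their tubes. Thus $x$ is either outside $\mathcal O$ and the closed tubes, or in an irregular obstacle, or on the wall of a tube. We exclude the three cases in turn.

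\smallskip
\emph{Step 3: contact away from the obstacles.} In this case $\Psi|_U$ has a local maximum at $x$. Suppose that some pin is within distance $\ell$ of $x$. By \eqref{Gminus}, it contributes at least $\frac14L^{-2}\ell^{-n-1/2}\geq\rho^{1/3}$ to $\M\Psi(x)$. By \eqref{Gminus}, \eqref{density} and \eqref{psi}, the other terms contribute at least $-C\rho L^2$. So $\M\Psi(x)>0$, contrary to \eqref{barrier}.

Otherwise $|\nabla\Psi(x)+e_d|\lesssim L/\ell$. Hence, by \eqref{psi} and \eqref{Gminus},
\[
\M\Psi(x)\geq\Delta g(x')-\sum_iq_i\kappa(|x-X_i|)-o(\rho D).
\]
By \eqref{density}, replacing $|x-X_i|$ by $|x'-y_i|$ and dropping the terms $L^{-2}$ changes the sum by $o(\rho D)$. Only pins with $|x'-y_i|\leq\lambda$ contribute, and for them $\psi(y_i)=\psi(x')+o(D)$. By \eqref{major} and (iii), the sum is therefore at most
\[
S(x',\sigma+\psi(x'))+MI(x')+o(\rho D)\leq(1+\delta/2)F_\rho+\Delta g(x')+o(\rho D).
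\]
It follows that $\M\Psi+F|\nabla\Psi|\geq\delta F_\rho/2-o(\rho D)>0$ at $x$, again contrary to \eqref{barrier}.

\smallskip
\emph{Step 4: contact in an irregular obstacle.} Let $|x-X_i|\leq1$ with $X_i$ irregular. At most $k$ pins are within horizontal distance $\ell$ of $x$, and the intervals $(t_j/2,bt_j)$, $0\leq j\leq k$, are disjoint. So for some $t=t_j$ no pin has its distance to $x$ in $(t/2,bt)$. We compare the terms of $\Psi$ on $\partial B_t(x)$ with their values at $x$.
\begin{itemize}
\item The term of $X_i$ increases by at least $\bar q\,(G_-(1)-G_-(2))\geq2^{-n}\bar q$.
\item The terms of the other pins within distance $t/2$ of $x$ do not decrease.
\item The remaining pins within horizontal distance $\ell$ lose at most $2\bar q/b$ each, hence at most $2^{-n-1}\bar q$ in total.
\item The term $-z$ loses at most $t_k$, and everything else changes by $o(1)$.
\end{itemize}
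Thus $\Psi\geq2^{-n-1}\bar q-t_k-o(1)>0$ on $\partial B_t(x)$. By \eqref{regular}, this sphere meets no tube, so it misses $U$. The component of $x$ in $U$ is then not large, a contradiction.

\smallskip
\emph{Step 5: contact on a tube.} Let $|x'-y_i|=r_1$ with $X_i$ regular, and let $z$ be the height of $x$. Since $\Psi\leq0$ on $K$ and $\Psi(x)=0$, \eqref{near} shows that $U$ has no point in $\mathcal C$ with $r=2r_1$ and height at most $\zeta$, where
\begin{equation}\label{rise}
\zeta=c_i-q_iG_-(2r_1)-o(q_ir_1^{2-n}),\qquad\zeta-z=(1+o(1))\,q_i\int_{r_1}^{2r_1}t^{1-n}dt.
\end{equation}
Define $a_0\leq 2$ by $a_0^{n-1}=(1-\ep/4)q_i$, and consider the catenoids of Lemma \ref{lem:cat} around the axis through $y_i$.

The upper sheet of $\Gamma_{a_0}$ rises between $r_1$ and $2r_1$ by less than $\zeta-z$, so it passes above $x$. The neck of $\Gamma_{a_0}$ is at distance $a_0\Theta(2r_1/a_0)\gg q_ir_1^{2-n}$ below $\zeta$, so the lower sheet passes below $x$. Hence $x\in C_{a_0}$. By Lemma \ref{lem:cat}, some $\Gamma_a$ with $a\geq a_0$ meets $\overline B_1(X_i)$, and necessarily $a\leq1$.

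If $n\geq3$, let $z_i+s'$ be the height to which the upper sheet of this catenoid is asymptotic. By \eqref{rise}, $z_i+s'=c_i+o(1)$, so $|s'-s_i|\leq\ep$ by \eqref{ci}. We also have $(s',a)\in\mathcal K$. Then \eqref{major} and $q_i\leq2$ give
\[
a^{n-1}\leq Q(s')\leq q_i-\ep<a_0^{n-1},
\]
a contradiction.

If $n=2$, then $z_i=\zeta+o(D)=c_i-q_iD+o(D)$, so $|s_i-q_i|\leq\ep/2$ by \eqref{ci}. From $a_0\leq1$ we get $q_i\leq1+\ep/2$. Thus $s'=\min(q_i,1)\in J$ satisfies $|s'-s_i|\leq\ep$ and $q_i\leq s'+\ep/2$. But \eqref{major} gives $q_i\geq s'+\ep$. This contradiction completes the proof of \eqref{claim}.

\smallskip
\emph{Step 6: conclusion.} Take $\sigma=W$. By (ii), $\Psi_W(x_*)\geq W-CD>0$. So $x_*\notin K$, that is, $x_*$ lies in the tube of a regular pin $X_i$. In particular $\psi(y_i)\geq-o(1)$. By \eqref{near}, \eqref{ci} and \eqref{claim}, $U$ has no point in $\mathcal C$ with $r_1\leq|x'-y_i|\leq3r_1$ and $z\leq W/2$.

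Choose $\bar z\in\{W/8,W/4\}$ with $|\bar z-z_i|\geq W/16$, and let $\xi=(\xi',\bar z)$ with $|\xi'-y_i|<r_1$. Take an axis within distance $1/2$ of $y_i$ and at distance at least $1/2$ from $\xi'$. Choose $\zeta=\bar z+o(W)$ so that the neck of $\Gamma_{1/2}$ is at height $\bar z$. Then $\xi\in C_{1/2}$. All the $\Gamma_a$ stay within $o(W)$ of the height $\bar z$, so they miss the obstacle. Lemma \ref{lem:cat} gives $\xi\notin U$.

Hence the component of $x_*$ in $U$ is contained in $\{|x'-y_i|<r_1,\ -1\leq z<\bar z\}$. It is not large, which is the final contradiction.
\end{proof}

\subsection*{The invasion of a ball}
The configurations of points in $\overline B_{11R}$ form a Polish space. So the event of Proposition \ref{prop:none} contains a compact set $\mathfrak C$ of configurations whose probability also tends to one. Removing points preserves the absence of blocking sets. We may therefore enlarge $\mathfrak C$ by all subsets of its members, which keeps it compact and makes it a decreasing event.

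A set flow is \emph{decreasing} if $Z_t\subset Z_s$ for $t\geq s$. A ball is \emph{clear} at time $t$ if it meets no large component of $Z_t$. For a decreasing flow, a clear ball remains clear.

\begin{lem}\label{lem:time}
There is $T=T(\rho,\delta,d)<\infty$ with the following property. If the configuration belongs to $\mathfrak C$, $Z$ is a decreasing set flow and $B_R$ is clear at time $t$, then $\overline B_{5R}$ is clear at time $t+T$.
\end{lem}

\begin{proof}
If not, there are configurations converging in $\mathfrak C$, and decreasing flows $Z^m$ for them, such that $B_R$ is clear at time $0$ and $\overline B_{5R}$ is not clear at time $m$. Let $Y^m_t=Z^m_t\cap\overline B_{10R}$, and let $V^m_t$ be the union of the large components of $Y^m_t$. These sets are compact, decrease with $t$ and miss $B_R$. They meet $\overline B_{5R}$ for $t\leq m$, because a component of $Z_t^m$ that leaves $\overline B_{10R}$ does so through components of $Y^m_t$ which reach $\partial B_{10R}$.

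For any finite cover of $\overline B_{10R}$, the number of its members met by $V_t^m$ is nonincreasing in $t$. So we can find $\tau_m\leq m-2$ such that the Hausdorff distance between $V^m_{\tau_m}$ and $V^m_{\tau_m+2}$ tends to zero. Along a subsequence both sets converge to a compact set $U$. It misses $B_R$, meets $\overline B_{5R}$ and has only large components.

The set $V^m_{\tau_m}$ is a closed union of components of the compact set $Y^m_{\tau_m}$. It therefore has a neighborhood $N_m$ which is open and closed in $Y^m_{\tau_m}$ and lies within distance $1/m$ of it. For $\tau_m\leq t\leq\tau_m+2$ let $\widetilde Y^m_t=Y^m_t\cap N_m$. This set is relatively open in $Y^m$, so it satisfies \eqref{flow} in $B_{10R}\times(\tau_m,\tau_m+2)$. Since $V^m_{\tau_m+2}\subset\widetilde Y^m_t\subset N_m$, it converges to $U$ uniformly in $t$.

Let $\Psi|_U$ have a local maximum at a point $x\in B_{10R}$ outside the limiting obstacles. After subtracting $|\cdot-x|^4$, the maximum is strict. Then $\Psi-(t-\tau_m-1)^2$ has local maxima on $\widetilde Y^m$ at points $(x_m,s_m)$ with $x_m\to x$ and $s_m-\tau_m\to1$. Passing to the limit in \eqref{flow} gives \eqref{barrier}. So $U$ is a blocking set for a configuration in $\mathfrak C$, which is impossible.
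\end{proof}

\subsection*{The proof of Theorem \ref{thm:move}}
Call a site $v$ of the lattice $(R/d)\Z^d$ good if the configuration seen from $v$ belongs to $\mathfrak C$. The range of dependence is bounded in lattice units. By \cite{LSS}, for small $\rho$ the bonds with two good endpoints contain an independent bond percolation with parameter close to one. Let $\mathcal I$ be its infinite cluster. Almost surely it has the following two properties.
\begin{itemize}
\item[(a)] For each $v_1\in\mathcal I$ and all large $m$, every site of $\mathcal I\cap B_m$ is joined to $v_1$ by an open path with at most $Cm$ steps \cite[Corollary 1.3]{AP}.
\item[(b)] For all large $m$, every connected set of sites which meets $B_m$ and has diameter at least $C\log m$ meets $\mathcal I$.
\end{itemize}
Property (b) is the usual Peierls estimate. If a finite connected set of sites misses $\mathcal I$, the union of the clusters that it meets is enclosed by a connected surface of plaquettes dual to closed bonds. The size of this surface is at least proportional to the diameter of the set. In this last part of the proof, constants may depend on $\rho$.

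Consider the event that $\overline B_R(v)$ meets no obstacle and $v$ belongs to an infinite cluster of good sites. It is the intersection of two decreasing events of positive probability, so it has positive probability by the Harris inequality. By the ergodic theorem, it occurs almost surely for some $v_0$ with $B_R(v_0)\subset\{z<0\}$.

Let $Z$ be the largest set flow starting from the complement of $B_R(v_0)$. It contains the motion, so it is enough to prove that $Z$ is ballistic. For $n/F<R'<R$, a first contact of $Z$ with $\partial B_{R'}(v_0)$ would contradict \eqref{flow}. Thus $Z_s\subset Z_0$ for all $s$. By maximality, $Z_{s+t}\subset Z_t$, so $Z$ is decreasing.

If $v$ is good and $B_R(v)$ is clear at time $t$, Lemma \ref{lem:time} shows that $B_R(v')$ is clear at time $t+T$ for each neighbor $v'$ of $v$. By (b), the good cluster of $v_0$ contains a site of $\mathcal I$. By (a), there is a deterministic $c_0>0$ such that, for large $t$, the ball $B_R(v)$ is clear at time $t$ for all $v\in\mathcal I\cap B_{2c_0t}$.

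Suppose that a component of $Z_t$ meets $B_{c_0t}$ and has diameter greater than $C_0\log t$. For large $t$ it is large. The vertices of the closed lattice cubes that it meets form a connected set, and each of them is at distance less than $R$ from it. If $C_0$ is large enough, (b) shows that one of these vertices belongs to $\mathcal I\cap B_{2c_0t}$. The corresponding ball is not clear, a contradiction. \qed

\end{document}
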